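\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\rd{\bR^d}
\def\cF{\mathcal{F}}
\def\cB{\mathcal{B}}
\def\cQ{\mathcal{Q}}
\def\lan{\langle}
\def\ran{\rangle}
\def\wh{\widehat}
\def\veps{\varepsilon}

\begin{document}

\title[Restriction and Strichartz estimates for $C^2$ hypersurfaces]{Phase space analysis of restriction and Strichartz estimates for $C^2$ hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint Stein--Tomas restriction theorem for all $C^2$ hypersurfaces with non-vanishing Gaussian curvature, in every dimension and signature, although the Fourier decay behind the classical proof fails at this regularity. We do the same for the Strichartz estimates (with the Keel--Tao endpoint), for Stein's maximal theorem and for Hlawka's lattice point bound, whose exponent is optimal for $C^2$ bodies. The proofs start from a Gabor analysis of Fresnel functions with rough phase.
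\end{abstract}
\maketitle

\section{Introduction}
Let $S\subset\bR^{d+1}$ be a hypersurface, and let $\sigma$ be its surface measure restricted to a compact subset. The subject of this note is the restriction inequality
\begin{equation}\label{eq-st}
\|\wh f\|_{L^2(\sigma)}\le C\|f\|_{L^{p_k}(\bR^{d+1})},\qquad p_k=\frac{2(k+2)}{k+4},
\end{equation}
under the following assumptions:
\begin{itemize}
\item $S$ is of class $C^2$. No modulus of continuity is prescribed for the second derivatives.
\item At each point of $S$ at least $k\ge1$ principal curvatures are non-zero. Their signs are arbitrary.
\end{itemize}
For smooth $S$ this is the theorem of Tomas and Stein \cite{tomas,stein} if $k=d$, and of Greenleaf \cite{greenleaf} in general. The statement involves two derivatives of $S$, but the proof requires more, a point noted for instance in \cite{nicola}. Indeed, the proof rests on the decay $O(|z|^{-k/2})$ of the Fourier transform of smooth densities on $S$. For $k=d$, the stationary phase estimates with limited smoothness \cite{abz,leeoh} obtain this decay from a number of derivatives that grows with $d$. This is unavoidable: we show in Proposition \ref{prop-counter} that at least $1+d/2$ derivatives are needed, and that in the class $C^2$ no decay exponent larger than $1$ is available in any dimension.

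For $C^2$ hypersurfaces, therefore, the general restriction theorem of Mockenhaupt, Mitsis and Bak--Seeger \cite{mock,mitsis,bakseeger} cannot go beyond the exponent $4/3$, while $p_d\to2$ as $d\to\infty$. Arguments based on the convolution of two measures on $S$ need no decay. They cover $C^2$ curves \cite{sjolin} and apply to surfaces in $\bR^3$ \cite{oberlin}, but they are tied to the exponent $4/3$ as well. If all the curvatures are positive, decoupling \cite{bd} yields a local form of \eqref{eq-st} with an $\veps$-loss. To the best of our knowledge it has remained open whether two derivatives suffice for \eqref{eq-st} in general when $k\ge3$. We prove that they do.

Writing $S$ locally as the graph of a function $\mu$ leads to the dispersive propagator $U_\mu(t)=e^{2\pi it\mu(D)}$, whose symbol at time one is the \emph{generalized Fresnel function} $F_\mu=e^{2\pi i\mu}$. For smooth, non-degenerate $\mu$, homogeneous of degree at least two, Mazzucchi, Nicola and Trapasso \cite{mnt} proved that $F_\mu$ belongs to the modulation space $M^{1,\infty}(\rd)$, and applied this to equations with point interactions. Their argument has two steps. The Gabor transform of $F_\mu$ concentrates near the graph of $\nabla\mu$. Then a lower bound for $|\nabla\mu(\xi)-\nabla\mu(\eta)|$ controls the diameter of the fibres of this region, so that a trivial bound suffices there. No stationary phase expansion is involved, and this is the idea that we borrow.

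Let $\cB_\Lambda(\rd)$ be the class of real functions $\mu\in C^1(\rd)$ such that
\begin{equation}\label{eq-bilip}
\Lambda^{-1}|\xi-\eta|\le|\nabla\mu(\xi)-\nabla\mu(\eta)|\le\Lambda|\xi-\eta|,\qquad \xi,\eta\in\rd.
\end{equation}
For such phases the Gabor transform of $F_\mu$ has long tails, and $F_\mu$ may fail to be in $M^{1,\infty}$. However, the tails come from a part of $F_\mu$ that is small in the uniform norm.

\begin{theorem}\label{thm-fresnel}
Let $\mu\in\cB_\Lambda(\rd)$. Then $F_\mu=\sum_{j\ge0}F_j$, where
\[
\|F_j\|_{L^\infty}\le C2^{-2j},\qquad \|F_j\|_{M^{1,\infty}}\le C2^{(d-2)j},
\]
and $C$ depends only on $d$ and $\Lambda$.
\end{theorem}

The estimates behind this decomposition lead to our main result.

\begin{theorem}\label{thm-st}
Let $S\subset\bR^{d+1}$ be a $C^2$ hypersurface with at least $k\ge1$ non-zero principal curvatures at each point. Then \eqref{eq-st} holds for all Schwartz functions $f$.
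\end{theorem}

There is also a global version in mixed norms. We call a pair $(p,q)$ \emph{$k$-admissible} if $2\le p\le\infty$, $2\le q<\infty$ and $2/p+k/q=k/2$.

\begin{theorem}\label{thm-str}
Let $\mu\in\cB_\Lambda(\rd)$, and let $(p,q)$, $(\tilde p,\tilde q)$ be $d$-admissible. Then
\[
\|U_\mu(t)f\|_{L^p_tL^q_x}\le C\|f\|_{L^2},\qquad
\Big\|\int_{s<t}U_\mu(t-s)F(s)\,ds\Big\|_{L^{\tilde p}_tL^{\tilde q}_x}\le C\|F\|_{L^{p'}_tL^{q'}_x}
\]
on $\bR\times\rd$, where $C$ depends only on $d$, $\Lambda$ and the exponents.
\end{theorem}

For $d\ge3$ this includes the endpoint $(2,\frac{2d}{d-2})$ of Keel and Tao \cite{keeltao}. Their theorem cannot be invoked, since the $L^{q'}\to L^q$ dispersive estimate can fail for every $q>\frac{2d}{d-2}$ (Proposition \ref{prop-counter}). Instead we smooth the phase at a resolution that is left free, bound the error by a small multiple of the best constant in the inequality to be proved, and absorb it.

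The same device applies to two more classical consequences of curvature. For smooth $S$ the next result is due to Stein, Greenleaf and Rubio de Francia \cite{stein76,greenleaf,rubio}.

\begin{theorem}\label{thm-max}
Let $S$ be as in Theorem \ref{thm-st}, with $k\ge2$. For $p>(k+1)/k$ and $f\in C_c(\bR^{d+1})$ we have
\[
\Big\|\sup_{s>0}\int|f(\cdot-sz)|\,d\sigma(z)\Big\|_{L^p}\le C\|f\|_{L^p}.
\]
\end{theorem}

Finally, van der Corput \cite{vdc} proved that the lattice point discrepancy of a planar $C^2$ oval dilated by $R$ is $O(R^{2/3})$, and Jarn\'ik \cite{jarnik} showed that this exponent is optimal. The higher-dimensional bound of Hlawka and Herz \cite{hlawka,herz} relies on Fourier decay, hence on many derivatives. We are not aware of an earlier $C^2$ version of it.

\begin{theorem}\label{thm-lattice}
Let $\Omega\subset\bR^{d+1}$ be a compact convex body with $C^2$ boundary of positive Gaussian curvature. Then
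\[
\#(R\Omega\cap\bZ^{d+1})=|\Omega|R^{d+1}+O\big(R^{\frac{d(d+1)}{d+2}}\big),\qquad R\to\infty.
\]
For every $d\ge1$, no smaller exponent is valid for all such bodies.
\end{theorem}

\section{Preliminaries}
\subsection{Notation}
We set $e(u)=e^{2\pi iu}$, $\lan x\ran=(1+|x|^2)^{1/2}$ and $\wh F(x)=\cF F(x)=\int e(-x\cdot\xi)F(\xi)\,d\xi$. The Fourier multiplier with symbol $F$ is $F(D)$. We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the dimension, on $\Lambda$, on the exponents and on any fixed surface or cutoff, but not on the scale parameters. The norm of $L^p_tL^q_x$ is denoted by $\|\cdot\|_{p,q}$.

We fix a Schwartz function $\varphi$ on $\bR$ such that $\wh\varphi=1$ on $[-1,1]$ and $\wh\varphi$ is supported in $[-2,2]$. We define $\psi$ by $\wh\psi(t)=\wh\varphi(t/2)-\wh\varphi(t)$, so that $\wh\psi$ is supported in $\{1\le|t|\le4\}$.

\subsection{Gabor analysis and two elementary facts}
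Fix an even function $g\in C_c^\infty(\rd)$, supported in the unit ball, with $g\ge0$ and $\int g=1$. The Gabor transform and the $M^{1,\infty}$ norm are given by
\[
V_gF(\xi,x)=\int F(\eta)g(\eta-\xi)e(-x\cdot\eta)\,d\eta,\qquad
\|F\|_{M^{1,\infty}}=\sup_x\int|V_gF(\xi,x)|\,d\xi;
\]
see \cite{gro}. Note that $\int_{B_R}V_gF(\xi,\cdot)\,d\xi$ is the Fourier transform of $F\cdot(g*1_{B_R})$, where $B_R$ is the ball of radius $R$ about the origin. Letting $R\to\infty$, for $F\in L^\infty\cap M^{1,\infty}$ we obtain
\begin{equation}\label{eq-marginal}
\wh F(x)=\int V_gF(\xi,x)\,d\xi,\qquad \|F(D)\|_{L^1\to L^\infty}\le\|F\|_{M^{1,\infty}}.
\end{equation}

\begin{proposition}\label{prop-elem}
The following hold.
\begin{enumerate}
\item Write $\xi=(\xi',\xi'')\in\bR^k\times\bR^{d-k}$. Let $\mu$ be real and $C^2$ near $\xi_0$, with $\nabla^2_{\xi'}\mu(\xi_0)$ invertible. Then $\mu$ agrees near $\xi_0$ with a function in $C^2(\rd)$ whose sections at fixed $\xi''$ all belong to $\cB_\Lambda(\bR^k)$, for some $\Lambda$.
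\item Let $2<q<\infty$ and $f\in L^{q'}$. Then $f=\sum_{m\in\bZ}f_m$, where
\[
\|f_m\|_{L^u}\lesssim 2^{m(1/u-1/q')}c_m\quad(1\le u\le2),\qquad \sum_mc_m^2\lesssim\|f\|_{L^{q'}}^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $P$ be the second-order Taylor polynomial of $\mu$ at $\xi_0$, and let $\theta\in C_c^\infty$ be equal to $1$ near $0$. The Hessian of $\theta((\xi-\xi_0)/\delta)(\mu-P)$ tends uniformly to zero as $\delta\to0$. It suffices to add $P$ to this function, with $\delta$ small.

(2) This is the atomic decomposition used in \cite{keeltao}. Let $f^*$ be the decreasing rearrangement of $f$. Set $c_m=2^{m/q'}f^*(2^m)$, and let $f_m$ be the restriction of $f$ to the set $\{f^*(2^{m+1})<|f|\le f^*(2^m)\}$. This set has measure at most $2^{m+1}$. Moreover $\sum c_m^{q'}\le2\|f\|_{L^{q'}}^{q'}$, and $q'<2$.
\end{proof}

By (1), the measure $\sigma$ in Theorems \ref{thm-st} and \ref{thm-max} is dominated by a finite sum of rotations of measures of the form
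\begin{equation}\label{eq-model}
a(\xi)\,\delta(\tau-\mu(\xi)),\qquad 0\le a\in C_c^\infty(\rd),\quad \mu\in C^2(\rd),\quad\mu(\cdot,\xi'')\in\cB_\Lambda(\bR^k).
\end{equation}
Indeed, near a given point of $S$ one takes the $\tau$-axis along the normal and the $\xi'$-axes along principal directions with non-zero curvature.

\section{Proof of Theorem \ref{thm-fresnel}}
Throughout this section $\mu\in\cB_\Lambda(\rd)$.

\begin{definition}
For $r>0$ we set $\mu_r=\mu*r^dg(r\,\cdot)$. For a smooth amplitude $b$ we set
\[
[b]_r=\max_{|\alpha|\le d+1}r^{-|\alpha|}\|\partial^\alpha b\|_{L^\infty}.
\]
\end{definition}

Since $g$ is even and $\nabla\mu$ is Lipschitz, we have
\begin{equation}\label{eq-moll}
|\mu_r-\mu|\le\Lambda r^{-2},\qquad|\nabla\mu_r-\nabla\mu|\le\Lambda r^{-1},\qquad|\partial^\alpha\mu_r|\lesssim r^{|\alpha|-2}\quad(|\alpha|\ge2).
\end{equation}
Smoothing at the scale of the wave packets, which here means $r=1$, is familiar from the work of Smith and Tataru on rough coefficients \cite{smith,tataru}. We need all the finer scales too. The next proposition is the two-step argument of \cite{mnt}, with the dependence on $r$ made explicit.

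\begin{proposition}\label{prop-gabor}
For $r\ge1$ we have
\begin{equation}\label{eq-gabor}
|V_g(bF_{\mu_r})(\xi,x)|\lesssim[b]_r\Big\lan\frac{x-\nabla\mu(\xi)}r\Big\ran^{-d-1},\qquad\|bF_{\mu_r}\|_{M^{1,\infty}}\lesssim r^d[b]_r.
\end{equation}
If $t\ne0$, $\lambda\ge|t|^{1/2}$ and $E$ is the $|t|^{-1/2}$-neighbourhood of the support of $b$, then
\begin{equation}\label{eq-kernel}
|\cF(b\,e(t\mu_\lambda))(x)|\lesssim[b]_\lambda\int_E\Big\lan\frac{x-t\nabla\mu(\xi)}\lambda\Big\ran^{-d-1}d\xi\lesssim[b]_\lambda\Big(\frac\lambda{|t|}\Big)^d.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\xi$ and set $\phi(\eta)=\mu_r(\xi+\eta)-\nabla\mu(\xi)\cdot\eta$. By \eqref{eq-bilip} and \eqref{eq-moll}, we have $|\partial^\alpha\phi(\eta)|\lesssim r^{|\alpha|}$ for $|\eta|\le1$ and $1\le|\alpha|\le d+1$. Hence the function $h(\eta)=b(\xi+\eta)g(\eta)e(\phi(\eta))$, which is supported in the unit ball, satisfies $[h]_r\lesssim[b]_r$. Since
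\[
|V_g(bF_{\mu_r})(\xi,x)|=|\wh h(x-\nabla\mu(\xi))|,
\]
integration by parts gives the first bound in \eqref{eq-gabor}.

By the lower bound in \eqref{eq-bilip}, for each $x$ and $j\ge0$ the set $\{\xi:|x-\nabla\mu(\xi)|\le2^jr\}$ has diameter at most $2^{j+1}\Lambda r$. Therefore
\[
\int\Big\lan\frac{x-\nabla\mu(\xi)}r\Big\ran^{-d-1}d\xi\lesssim\sum_{j\ge0}2^{-j(d+1)}(2^jr)^d\lesssim r^d,
\]
which is the second bound.

The function $\nu(\eta)=t\mu(|t|^{-1/2}\eta)$ also belongs to $\cB_\Lambda(\rd)$. For $r=\lambda|t|^{-1/2}$ we have $\nu_r(\eta)=t\mu_\lambda(|t|^{-1/2}\eta)$ and $[b(|t|^{-1/2}\cdot)]_r=[b]_\lambda$. So \eqref{eq-kernel} follows from \eqref{eq-marginal} and the above bounds for $\nu$, after the substitution $\xi=|t|^{-1/2}\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fresnel}]
By \eqref{eq-moll} we have $[\mu_{2\lambda}-\mu_\lambda]_\lambda\lesssim\lambda^{-2}$. The chain rule then gives
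\begin{equation}\label{eq-incr}
\big[e(t(\mu_{2\lambda}-\mu_\lambda))-1\big]_\lambda\lesssim|t|\lambda^{-2},\qquad\lambda\ge|t|^{1/2}.
\end{equation}
Set $F_0=F_{\mu_1}$, and $F_j=F_{\mu_{2r}}-F_{\mu_r}$ with $r=2^{j-1}$ for $j\ge1$. The series $\sum F_j$ converges uniformly to $F_\mu$. By \eqref{eq-incr} with $t=1$, for $j\ge1$ we have $F_j=bF_{\mu_r}$ with $[b]_r\lesssim r^{-2}$. The claim follows from \eqref{eq-gabor}.
\end{proof}

\subsection{Dispersive estimates and their failure}

\begin{corollary}\label{cor-disp}
If $2\le q\le\infty$ and $d(\frac12-\frac1q)<1$, then $\|U_\mu(t)\|_{L^{q'}\to L^q}\lesssim|t|^{-d(\frac12-\frac1q)}$.
\end{corollary}

\begin{proof}
By the scaling used above we may assume $t=1$. Theorem \ref{thm-fresnel}, \eqref{eq-marginal} and interpolation give $\|F_j(D)\|_{L^{q'}\to L^q}\lesssim2^{j(d(1-2/q)-2)}$, and these bounds are summable.
\end{proof}

The threshold $1$ in this corollary cannot be raised.

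\begin{proposition}\label{prop-counter}
Let $\ell\ge2$ be an integer, and let $0\le\beta\in C_c^\infty(\rd\setminus\{0\})$ be non-trivial. There is a function $\mu\in C^\ell(\rd)\cap\cB_2(\rd)$ such that, for every $\kappa>\ell-1$,
\[
\limsup_{t\to\infty}\,t^\kappa\Big|\int\beta(\xi)e(t\mu(\xi))\,d\xi\Big|=\infty .
\]
In particular, for $\ell=2$ the estimate in Corollary \ref{cor-disp} fails whenever $d(\frac12-\frac1q)>1$.
\end{proposition}

\begin{proof}
Set $\mu^{(0)}(\xi)=|\xi|^2/2$ and
\[
\mu^{(j)}=\mu^{(j-1)}+\veps2^{-j}t_j^{-\ell}\beta\cos(2\pi t_j\mu^{(j-1)}),
\]
with $t_j\ge1$ to be chosen. As long as $\|\mu^{(j-1)}-\mu^{(0)}\|_{C^\ell}\le1$, the last term has $C^\ell$ norm $O(\veps2^{-j})$, uniformly in $t_j$. Hence, if $\veps$ is small, the smooth functions $\mu^{(j)}$ have no critical points on the support of $\beta$, and they converge to some $\mu\in C^\ell\cap\cB_2$.

Suppose that $t_1,\dots,t_{j-1}$ are fixed. We expand the exponential of the last term, and use the identity $2e(u)\cos(2\pi u)=1+e(2u)$ and non-stationary phase. As $t_j\to\infty$, this gives
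\[
\int\beta\,e(t_j\mu^{(j)})=\pi i\veps2^{-j}t_j^{1-\ell}\int\beta^2+O(t_j^{2-2\ell}).
\]
Choose $t_j\ge\max\{2^{j^2},t_{j-1}^2\}$, with $t_0=1$, so large that the error is less than half of the main term in modulus. Since $t_j|\mu-\mu^{(j)}|\lesssim t_j^{1-2\ell}$, we obtain $|\int\beta\,e(t_j\mu)|\gtrsim t_j^{1-\ell-1/j}$ for large $j$.

For the last assertion, note that the integral equals $\lan U_\mu(t)f_1,f_2\ran$ for two fixed Schwartz functions $f_1,f_2$.
\end{proof}

\section{Proof of Theorems \ref{thm-st} and \ref{thm-str}}
Both theorems follow from a criterion in which the dispersive estimate is required only for approximations of the phase, with a constant that may grow like any fixed power of the accuracy. The decompositions in its proof are those of \cite{keeltao}. What we add is the comparison in Step 2 and the resulting bootstrap.

\begin{proposition}\label{prop-abs}
Let $\mu,\chi\colon\rd\to\bR$ be measurable, with $|\chi|\le1$, and let $k,\Lambda>0$ and $N\ge2$. Assume that for all $T>0$ and $r\ge2$ there is a real measurable function $\tilde\mu$ such that
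\begin{equation}\label{eq-hyp}
|\tilde\mu-\mu|\le\frac{\Lambda}{Tr^2},\qquad\|\cF(\chi^2e(t\tilde\mu))\|_{L^\infty}\le\Lambda r^NT^{-k/2}\quad(T\le t\le4T).
\end{equation}
Set $W(t)=\chi(D)U_\mu(t)$. Then, for $k$-admissible pairs $(p,q)$ and $(\tilde p,\tilde q)$,
\[
\|W(t)f\|_{p,q}\lesssim\|f\|_{L^2},\qquad\Big\|\int_{s<t}W(t)W(s)^*F(s)\,ds\Big\|_{\tilde p,\tilde q}\lesssim\|F\|_{p',q'},
\]
with constants depending only on $k,\Lambda,N$ and the exponents.
\end{proposition}

\begin{proof}
We may assume $q,\tilde q>2$. Indeed, the first estimate is trivial for $q=2$, and if $q=2$ or $\tilde q=2$ the second one follows from the first by duality.

\emph{Step 1: reduction.} Multiplying $\chi$ by $e^{-\veps|\xi|^2}$ preserves \eqref{eq-hyp}, because the Fourier transform is convolved with a probability density. We make this change and restrict all times to a bounded interval. Our bounds will depend neither on $\veps$ nor on the interval, so both truncations can be removed at the end.

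After the truncations there is a smallest finite $A\ge1$ such that $W$ has norm at most $A$ from $L^2$ to both $L^pL^q$ and $L^{\tilde p}L^{\tilde q}$. By duality,
\begin{equation}\label{eq-apriori}
\Big\|\int W(s)^*F(s)\,ds\Big\|_{L^2}\le A\min\{\|F\|_{p',q'},\|F\|_{\tilde p',\tilde q'}\}.
\end{equation}
For bounded, compactly supported $F$ and $G$ set
\[
\cQ(F,G)=\iint_{s<t}\lan W(s)^*F(s),W(t)^*G(t)\ran\,ds\,dt.
\]
We claim that, with $\delta=4/(N+2)\le1$,
\begin{equation}\label{eq-claim}
|\cQ(F,G)|\lesssim A^{2-\delta}\|F\|_{p',q'}\|G\|_{\tilde p',\tilde q'}.
\end{equation}
This suffices. Take first the two pairs to be equal. Since $\|\int W^*F\|^2_{L^2}=2\operatorname{Re}\cQ(F,F)$, we get $A^2\lesssim A^{2-\delta}$, hence $A\lesssim1$. This is the first estimate, and then \eqref{eq-claim} is the second one.

Up to a null set, $\{s<t\}$ is the disjoint union of the Whitney squares $I\times J$. Here $I$ and $J$ are non-adjacent dyadic intervals of the same length $T$, with adjacent parents, and $I$ lies to the left of $J$. On such a square $T\le t-s\le4T$, and each interval occurs in a bounded number of squares. Let $\cQ_{I,J}$ be the corresponding part of $\cQ$.

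\emph{Step 2: changing the phase.} Fix $I$, $J$ and $r\ge2$. Let $\tilde\cQ_{I,J}$ be defined as $\cQ_{I,J}$, with $\tilde\mu$ in place of $\mu$. Set $\nu=\tilde\mu-\mu$, and choose $t_0$ between $I$ and $J$. Expanding $e((t-s)\nu)=e((t_0-s)\nu)\,e((t-t_0)\nu)$ in power series, we find that $\tilde\cQ_{I,J}(F,G)$ equals
\[
\sum_{a,b\ge0}\frac{(2\pi i)^{a+b}}{a!\,b!}\Big\lan\nu(D)^{a+b}\int_I(t_0-s)^aW(s)^*F(s)\,ds,\int_J(t-t_0)^bW(t)^*G(t)\,dt\Big\ran .
\]
The term with $a=b=0$ is $\cQ_{I,J}(F,G)$. We estimate the other terms by \eqref{eq-apriori} and the first bound in \eqref{eq-hyp}, which produces the factor $e^{16\pi\Lambda/r^2}-1\lesssim r^{-2}$. We estimate $\tilde\cQ_{I,J}$ by the second bound in \eqref{eq-hyp}. The result is
\begin{equation}\label{eq-split}
|\cQ_{I,J}(F,G)|\lesssim r^NT^{-k/2}\|1_IF\|_{1,1}\|1_JG\|_{1,1}+\frac{A^2}{r^2}\|1_IF\|_{p',q'}\|1_JG\|_{\tilde p',\tilde q'} .
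\end{equation}

\emph{Step 3: atoms.} Apply Proposition \ref{prop-elem}(2) at each time, to write $F=\sum F_m$ and $G=\sum G_n$ with coefficients $c_m(s)$ and $\tilde c_n(t)$. Set
\[
x=m-\tfrac k2\log_2T,\qquad y=n-\tfrac k2\log_2T.
\]
By H\"older's inequality in time and admissibility, the three norms
\[
\|1_IF_m\|_{p',q'},\qquad\|1_IF_m\|_{1,2},\qquad\|1_IF_m\|_{1,1}
\]
are bounded by a constant times $\|c_m\|_{L^{p'}(I)}$, multiplied respectively by
\[
1,\qquad2^{-x(\frac12-\frac1q)},\qquad T^{k/4}2^{x/q}.
\]
The analogous bounds hold for $G_n$. We can estimate $\cQ_{I,J}(F_m,G_n)$ by Cauchy--Schwarz, using $\|W(t)\|_{L^2\to L^2}\le1$ on one factor and \eqref{eq-apriori} on the other, or else by \eqref{eq-split}. Thus
\[
|\cQ_{I,J}(F_m,G_n)|\lesssim\gamma\,\|c_m\|_{L^{p'}(I)}\|\tilde c_n\|_{L^{\tilde p'}(J)},
\]
where
\[
\gamma=\min\Big\{A2^{-x(\frac12-\frac1q)},\ A2^{-y(\frac12-\frac1{\tilde q})},\ \inf_{r\ge2}\big(r^N2^{\frac xq+\frac y{\tilde q}}+A^2r^{-2}\big)\Big\}.
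\]
The function
\[
\Phi(x,y)=\max\Big\{x\big(\tfrac12-\tfrac1q\big),\ y\big(\tfrac12-\tfrac1{\tilde q}\big),\ -\tfrac xq-\tfrac y{\tilde q}\Big\}
\]
is continuous, homogeneous of degree one and positive away from the origin. Hence $\Phi\gtrsim|x|+|y|$. If the maximum is attained by one of the first two entries, then $\gamma\le A2^{-\Phi}$. Otherwise we take $r=2(A^22^\Phi)^{1/(N+2)}$ and get $\gamma\lesssim A^{2-\delta}2^{-\delta\Phi/2}$. In all cases, for some $c>0$,
\[
\gamma\lesssim A^{2-\delta}2^{-2c(|x|+|y|)}.
\]

\emph{Step 4: summation.} For fixed $T$ we sum over $I$ and $J$ by Cauchy--Schwarz, using $p',\tilde p'\le2$. Then we sum over dyadic $T$, using $|x|+|y|\ge|m-n|$. This gives
\[
|\cQ(F,G)|\lesssim A^{2-\delta}\sum_{m,n}2^{-c|m-n|}\|c_m\|_{L^{p'}}\|\tilde c_n\|_{L^{\tilde p'}}.
\]
By Minkowski's inequality, $\sum_m\|c_m\|_{L^{p'}}^2\le\|(\sum_mc_m^2)^{1/2}\|^2_{L^{p'}}\lesssim\|F\|_{p',q'}^2$, and likewise for $G$. Young's inequality on $\bZ$ now yields \eqref{eq-claim}.
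\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-str}]
Take $\chi=1$ and $\tilde\mu=\mu_\lambda$, with $\lambda=rT^{1/2}$. Then $\lambda\ge t^{1/2}$ for $T\le t\le4T$. By \eqref{eq-moll} and \eqref{eq-kernel}, the assumption \eqref{eq-hyp} holds with $k=d$, $N=\max\{d,2\}$ and a larger $\Lambda$. Now apply Proposition \ref{prop-abs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-st}]
It suffices to treat the measure \eqref{eq-model}. Let $\chi=\chi(\xi'')$ be the indicator function of a ball in $\bR^{d-k}$, so large that $\chi a=a$. If $k=d$ we take $\chi=1$. Let $\tilde\mu$ be obtained by mollifying $\mu$ in the variables $\xi'$ only, with parameter $\lambda=rT^{1/2}$. Applying \eqref{eq-moll} and \eqref{eq-kernel} in $\bR^k$ and integrating in $\xi''$, we obtain \eqref{eq-hyp}.

The pair $(p_k',p_k')$ is $k$-admissible. Hence Proposition \ref{prop-abs} gives
\[
\Big\|\int e(x\cdot\xi+t\mu(\xi))h(\xi)a(\xi)^{1/2}\,d\xi\Big\|_{L^{p_k'}(\bR^{d+1})}\lesssim\|h\|_{L^2},
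\]
which is the dual form of \eqref{eq-st}.
\end{proof}

\begin{example}
Let $\mu\in C^2(\rd\setminus\{0\})$ be real and positively homogeneous of degree $m$, with $\operatorname{rank}\nabla^2\mu\ge k\ge1$ everywhere. For every $k$-admissible pair we have
\[
\|U_\mu(t)f\|_{p,q}\lesssim\|f\|_{\dot H^s},\qquad s=d\big(\tfrac12-\tfrac1q\big)-\tfrac mp .
\]
If $\wh f$ is supported in a fixed annulus, this follows from the last proof and a finite partition. The general case follows by scaling and the Littlewood--Paley inequality. For $k=d$ we get smoothing estimates of the type in \cite{kpv}, for the symbols of \cite{mnt} with $C^2$ in place of $C^\infty$. For $m=1$ and $k=d-1$ we get the wave estimates for $C^2$ light cones.
\end{example}

\begin{remark}
Corollary \ref{cor-disp} and the usual $TT^*$ argument already give the homogeneous estimates of Theorem \ref{thm-str} for $p>2$. The bootstrap is needed at $p=2$, where the series in the proof of the corollary diverges. We do not decide whether the corollary holds at $d(\frac12-\frac1q)=1$, nor whether the upper bound in \eqref{eq-bilip} can be dropped from Theorem \ref{thm-str}.
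\end{remark}

\section{Proof of Theorem \ref{thm-max}}
In this section the error made by smoothing the phase is dominated by translates of the measure itself.

\begin{proof}[Proof of Theorem \ref{thm-max}]
We may assume that $\sigma$ is the measure \eqref{eq-model} and, by interpolation with $L^\infty$, that $p\le2$. For a kernel $K$ on $\bR^{d+1}$ let $\|K\|_*$ be the norm on $L^p$ of the operator
\[
f\mapsto\sup_{s>0}|f*s^{-d-1}K(\cdot/s)|.
\]
Let $\star$ denote convolution in the variable $\tau$. Fix a smooth probability density $h$ supported in $[-1,1]$, write $h_y=h(\cdot-y)$, and set
\[
A=\sup_{y\in\bR}\,\lan y\ran^{-d-2}\|\sigma\star h_y\|_* .
\]
Since $\sigma\star h_y(z)\le C_h\lan y\ran^{d+2}\lan z\ran^{-d-2}$, the Hardy--Littlewood theorem shows that $A<\infty$. We prove that $A\lesssim1$ uniformly in $h$. The theorem then follows from Fatou's lemma, by letting $h$ tend to the Dirac mass.

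With $\psi_T=T\psi(T\cdot)$ and $T=1,2,4,\dots$, we have
\[
\sigma\star h_y=\sigma\star\varphi\star h_y+\sum_T\sigma\star\psi_T\star h_y .
\]
The first term is $O(\lan y\ran^{d+2}\lan z\ran^{-d-2})$ uniformly in $h$, so its norm is $O(\lan y\ran^{d+2})$. Given $T$ and $r\ge2$, let $\tilde\mu$ be as in the proof of Theorem \ref{thm-st}, and set
\[
K_T(\xi,\tau)=a(\xi)\psi_T(\tau-\tilde\mu(\xi)).
\]
Since $T|\mu-\tilde\mu|\le\Lambda r^{-2}$, the mean value theorem gives $|\sigma\star\psi_T-K_T|\lesssim r^{-2}\sigma\star w_T$, where $w_T(u)=T\lan Tu\ran^{-d-4}$. By positivity,
\begin{equation}\label{eq-maxerr}
\|(\sigma\star\psi_T-K_T)\star h_y\|_*\lesssim r^{-2}\int w_T(u)\|\sigma\star h_{y+u}\|_*\,du\lesssim r^{-2}A\lan y\ran^{d+2}.
\end{equation}

We treat $K_T\star h_y$ by the classical square function argument \cite{rubio,stein}. Its Fourier transform is
\[
m(x,t)=\wh h_y(t)\,\wh\psi(t/T)\,\cF\big(a\,e(-t\tilde\mu)\big)(x),
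\]
which is supported in $\{T\le|t|\le4T\}$. When $x\cdot\nabla_x+t\partial_t$ acts on the last factor, it replaces $a$ by a linear combination of $\operatorname{div}(\xi a)$, $ta\tilde\mu$ and $ta\,\xi\cdot\nabla\tilde\mu$. As functions of $\xi'$ these amplitudes satisfy $[\,\cdot\,]_\lambda\lesssim T$, because $\tilde\mu$ and $\nabla\tilde\mu$ are mollifications of locally bounded functions. Hence \eqref{eq-kernel}, applied in $\bR^k$, gives
\[
|m|\lesssim r^kT^{-k/2},\qquad|(x\cdot\nabla_x+t\partial_t)m|\lesssim\lan y\ran r^kT^{1-k/2}.
\]
We now use the inequality $\sup_s|u(s)|^2\le2\int_0^\infty|u(s)|\,|su'(s)|\,\frac{ds}s$, valid when $u$ vanishes at infinity, together with Cauchy--Schwarz and Plancherel's theorem. They show that the maximal operator of $K_T\star h_y$ has norm $O(\lan y\ran^{1/2}r^kT^{(1-k)/2})$ on $L^2$.

On the other hand $|K_T\star h_y(z)|\lesssim T\lan y\ran^{d+2}\lan z\ran^{-d-2}$, so the same operator has norm $O(T\lan y\ran^{d+2})$ on $L^{p_0}$ for every $p_0>1$. Since $p>(k+1)/k$, interpolation with $p_0$ close to $1$ gives, for some $\veps>0$,
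\begin{equation}\label{eq-maxmain}
\|K_T\star h_y\|_*\lesssim r^kT^{-\veps}\lan y\ran^{d+2}.
\end{equation}
Take $r=r_0T^{\veps/(2k)}$, and sum \eqref{eq-maxerr} and \eqref{eq-maxmain} over $T$. We obtain $A\le Cr_0^k+Cr_0^{-2}A$, with $C$ independent of $h$ and of $r_0\ge2$. It remains to choose $r_0$ large.
\end{proof}

\section{Proof of Theorem \ref{thm-lattice}}
For large $R$ set
\[
H_0=R^{\frac d{d+2}},\qquad D_0=R^d/H_0=(RH_0)^{d/2}=R^{\frac{d(d+1)}{d+2}},
\]
and let $\mathsf s(u)=u-\lfloor u\rfloor-\frac12$.

\begin{proof}[Proof of Theorem \ref{thm-lattice}]
\emph{Step 1: reduction to a discrepancy.} By a smooth partition of unity, it suffices to compare $\sum_{z\in\bZ^{d+1}}(\beta1_\Omega)(z/R)$ with $R^{d+1}\int_\Omega\beta$, where $0\le\beta\in C_c^\infty(\bR^{d+1})$ has small support. If the support lies in the interior of $\Omega$, the difference is $O(1)$ by Poisson summation. Otherwise, after permuting and reflecting the coordinates, we have $\beta1_\Omega=\beta1_{\{\tau\le\mu(\xi)\}}$. By Proposition \ref{prop-elem}(1) we may take $\mu\in C^2\cap\cB_\Lambda(\rd)$.

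For each $j\in\bZ^d$ we apply the Euler--Maclaurin formula
\[
\sum_{l\le u}f(l)=\int_{-\infty}^uf-\mathsf s(u)f(u)+O(\|f''\|_{L^1})
\]
with $f=\beta(j/R,\cdot/R)$ and $u=u_j:=R\mu(j/R)$. The errors add up to $O(R^{d-1})$. By the midpoint rule for the $C^2$ function $\xi\mapsto\int_{-\infty}^{\mu(\xi)}\beta(\xi,\tau)\,d\tau$, the integrals add up to $R^{d+1}\int_\Omega\beta+O(R^{d-1})$. As $R^{d-1}\le D_0$, it remains to prove that
\[
D:=\sup_{y\in\bR}\Big|\sum_ja_j\,\mathsf s(u_j+y)\Big|\lesssim D_0,\qquad a_j:=\beta(j/R,\mu(j/R))\ge0 .
\]
Clearly $D\le\sum a_j\lesssim R^d$. The indicator function of a half-open arc of $\bR/\bZ$ equals its length plus a difference of two translates of $\mathsf s$. Hence, for $H\ge1/2$ and every $y$,
\begin{equation}\label{eq-arcs}
\sum_ja_j\sum_{l\in\bZ}\lan H(u_j+y+l)\ran^{-2}\lesssim R^d/H+D.
\end{equation}

\emph{Step 2: dyadic pieces.} Let $h=H_0h_1(H_0\cdot)$, where $h_1$ is a fixed smooth probability density supported in $[0,1]$. Since $\mathsf s(u)\le\mathsf s(u-v)+v$ for $v\ge0$, we have
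\[
\mathsf s*h(u+H_0^{-1})-H_0^{-1}\le\mathsf s(u)\le\mathsf s*h(u)+H_0^{-1}.
\]
The Fourier series of $\mathsf s$ gives $\mathsf s*h=\sum_H\mathsf s_H$, where $H=\frac12,1,2,\dots$ and
\[
\mathsf s_H(u)=\frac1H\sum_{n\in\bZ}\wh\theta_H\Big(\frac nH\Big)e(nu)=\sum_{l\in\bZ}\theta_H(H(u+l)),\qquad\wh\theta_H(t)=-\frac{\wh\psi(t)\wh h(Ht)}{2\pi it}.
\]
With $\omega=H/H_0$, each Schwartz seminorm of $\theta_H$ is $O(\lan\omega\ran^{-d})$. Setting $\Sigma_H(y)=\sum_ja_j\,\mathsf s_H(u_j+y)$, we thus have
\begin{equation}\label{eq-D}
D\le CD_0+\sum_H\sup_y|\Sigma_H(y)|.
\end{equation}
Let $2\le r\le(RH)^{1/2}$ and $\lambda=r(RH)^{1/2}$. Define $\tilde\Sigma_H$ as $\Sigma_H$, with $\mu_\lambda$ in place of $\mu$ in both $a_j$ and $u_j$. By \eqref{eq-moll} this changes $a_j$ and $u_j$ by $O(r^{-2}/H)$. There are $O(R^d)$ relevant indices $j$, so the mean value theorem and \eqref{eq-arcs} give
\begin{equation}\label{eq-laterr}
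|\Sigma_H-\tilde\Sigma_H|\lesssim\lan\omega\ran^{-d}r^{-2}(D_0/\omega+D).
\end{equation}

\emph{Step 3: the smoothed sum.} Let $H\le|n|\le4H$ and $t=nR$. Suppose that $b$ is supported in a fixed ball and that $|t|^{1/2}\le\rho\le|t|$. We claim that
\begin{equation}\label{eq-poisson}
\Big|\sum_{j\in\bZ^d}\big(b\,e(t\mu_\rho)\big)(j/R)\Big|\le R^d\sum_{l\in\bZ^d}\big|\cF(b\,e(t\mu_\rho))(Rl)\big|\lesssim\rho^d[b]_\rho .
\end{equation}
The first inequality is Poisson summation. By \eqref{eq-kernel}, each of the $O(H^d)$ terms with $|l|\le CH$ is $O([b]_\rho(\rho/|t|)^d)$. If $C$ is large, the first bound in \eqref{eq-kernel} shows that the other terms are $O([b]_\rho(\rho/(R|l|))^{d+1})$. These add up to $O([b]_\rho(\rho/R)^d)$, since $\rho\lesssim RH$. This proves \eqref{eq-poisson}.

Set $G_\rho(\xi)=\beta(\xi,\mu_\rho(\xi))e(t\mu_\rho(\xi))$. By \eqref{eq-moll} and \eqref{eq-incr}, we have $G_{2\rho}-G_\rho=b\,e(t\mu_\rho)$ with $[b]_\rho\lesssim|t|\rho^{-2}$. We telescope $G_\lambda$ along $\rho=\lambda,\lambda/2,\dots$, stopping at the value in $[|t|^{1/2},2|t|^{1/2})$, where the amplitude of $G_\rho$ has $[\,\cdot\,]_\rho\lesssim1$. Then \eqref{eq-poisson} gives
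\[
\Big|\sum_jG_\lambda(j/R)\Big|\lesssim\sum_\rho|t|\rho^{d-2}\lesssim|t|^{d/2}r^{d-1}.
\]
Inserting this bound in the Fourier series of $\mathsf s_H$, we obtain
\begin{equation}\label{eq-latmain}
|\tilde\Sigma_H|\lesssim\lan\omega\ran^{-d}D_0\,\omega^{d/2}r^{d-1}.
\end{equation}

Now choose $r=r_0\max\{1,\omega^{-(d+1)/(2d)}\}$, with $r_0\ge2$ fixed. This is allowed for large $R$, because $r\lesssim r_0R^{(d+1)/(2d+4)}=o(R^{1/2})$. For $\omega\le1$ we have
\[
r^{-2}/\omega=r_0^{-2}\omega^{1/d},\qquad\omega^{d/2}r^{d-1}=r_0^{d-1}\omega^{1/(2d)}.
\]
Hence \eqref{eq-laterr} and \eqref{eq-latmain} can be summed over all $H$, and \eqref{eq-D} becomes $D\le Cr_0^{d-1}D_0+Cr_0^{-2}D$. For large $r_0$ this gives $D\lesssim D_0$, which proves the asymptotic formula.

\emph{Step 4: optimality.} In the spirit of \cite{jarnik}, we bend the boundary towards nearby lattice points. Let $X$ be a small closed ball about the constant $1$ in $C^2(\mathbb S^d)$. For $\varrho\in X$ the body $\Omega_\varrho$ with radial function $\varrho$ is convex, with positive curvature. Let $\Delta_\varrho(R)$ be its lattice point remainder. Suppose that, for some $0\le\alpha<\frac{d(d+1)}{d+2}$, the set $X$ is the union of the sets
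\[
X_n=\{\varrho\in X:|\Delta_\varrho(R)|\le nR^\alpha\text{ for all }R>1\},\qquad n\ge1.
\]
These sets are closed, as one sees by enclosing a limit body between two nearby dilates of an approximating one. By Baire's theorem some $X_n$ contains an open ball of $C^2(\mathbb S^d)$. Let $\varrho$ be its centre.

Fix a small $\eta>0$ and set $\veps=R^{-(d+1)/(d+2)}$, so that $\veps^2R^{d+1}=D_0$. Let $M$ be the number of lattice points in $(1+\eta\veps^2)R\Omega_\varrho\setminus R\Omega_\varrho$. Since $\varrho\in X_n$, we have $M\gtrsim\eta D_0$ for large $R$. Choose $\chi\colon\mathbb S^d\to[0,1]$ equal to $1$ at the directions of these points, supported within distance $\veps$ of those directions, and such that $\|\chi\|_{C^2}\lesssim\veps^{-2}$.

If $\eta$ is small, independently of $R$, then $\varrho'=(1+\eta\veps^2\chi)\varrho$ belongs to $X_n$. The body $R\Omega_{\varrho'}$ contains $M$ more lattice points than $R\Omega_\varrho$, while its volume is larger by only $O(M\eta\veps^{d+2}R^{d+1})=O(\eta M)$. Thus, for small $\eta$,
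\[
\eta D_0\lesssim M/2\le\Delta_{\varrho'}(R)-\Delta_\varrho(R)\le2nR^\alpha,
\]
which is false for large $R$.
\end{proof}

\end{document}
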